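# The communication complexity of secret key agreement is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Csiszár and Narayan asked for the least rate $R_{\rm SK}$ of public discussion that achieves the secret key capacity of a finite memoryless source. We prove that no algorithm approximates $R_{\rm SK}$ to within one bit, even for four terminals. The same holds for the rate-limited key capacity, for amortized three-party communication complexity, and for the capacity of five-node discrete memoryless networks. We also refute the conjecture that linear discussion is optimal for finite linear sources.

## 1. Introduction

In the source model of Csiszár and Narayan [1], each of $m$ terminals observes its own component of $n$ independent copies of a finite random vector $X$. The terminals discuss interactively over a public channel, producing a transcript $F$. They then agree on a key $K$ from an alphabet of size $2^{O(n)}$. Both the error probability and $I(K;F)$ must tend to zero.

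Let $C_S(R)$ be the supremum of $\liminf H(K)/n$ over schemes whose transcripts take at most $2^{nR+o(n)}$ values. The secret key capacity and the communication complexity are
$$C_S=\sup_R C_S(R),\qquad R_{\rm SK}=\inf\{R:C_S(R)=C_S\}.$$
The capacity is the value of a linear program [1]. Determining $R_{\rm SK}$ was posed as an open problem in [1, §VI]. Mukherjee and Kashyap [2] close their paper with the problem of finding computable expressions for it.

### Previous results

For two terminals, Tyagi [3] characterized $R_{\rm SK}$, and Liu, Cuff and Verdú [4] characterized the rate tradeoff. Mukherjee and Kashyap [2] computed $R_{\rm SK}$ for Type $\mathcal S$ uniform hypergraph PIN models. General bounds and further exact cases appear in [5, 6]. The strongest multiterminal result is due to Chan [7]: for every hypergraphical source, $C_S(R)$ and $R_{\rm SK}$ are given by linear programs. That paper leaves open the conjecture that linear schemes are optimal for all finite linear sources.

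Network coding solvability, conditional independence implication and membership in the almost entropic cone are undecidable [8, 9, 10]. Those theorems concern exact questions about an unbounded number of variables, and they do not exclude numerical approximation. Inapproximability is known for channels with memory [11]. I know of no earlier result excluding every approximation algorithm for an optimal rate in a classical, finite, memoryless model with vanishing error.

### New results

Sources and channels are given as finite tables of rational probabilities. Logarithms are binary.

**Theorem 1.** Fix $m\ge4$. No algorithm does any of the following for all $m$-terminal sources:

- **(a)** compute $R_{\rm SK}$ to within one bit;
- **(b)** given also an integer $R$, compute $C_S(R)$ to within one bit;
- **(c)** list rational lower bounds on $R_{\rm SK}$ whose supremum is $R_{\rm SK}$.

Thus the problem of Csiszár and Narayan has no general solution that can be evaluated numerically, single-letter or otherwise. Every algorithmically generated hierarchy of converse bounds is loose on some four-terminal source. The theorem also holds with private randomization, and with weak or perfect secrecy.

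**Theorem 2.** No algorithm computes any of the following to within one bit:

- **(a)** the amortized communication complexity of a function of three parties' inputs under a given distribution;
- **(b)** the optimal rate of computation broadcast [14] to three receivers;
- **(c)** the multicast capacity of a discrete memoryless network with one sender, one relay and three receivers.

Part (a) contrasts with the two-party case, where amortized communication is characterized by information complexity [12], and information complexity is computable [13].

**Theorem 3.** There is a binary linear source for which capacity-achieving $\mathbb F_2$-linear discussion requires a rate strictly greater than $R_{\rm SK}$.

### Method

Bowen, Chapman, Lubotzky and Vidick [15, 16], building on $\mathsf{MIP}^*=\mathsf{RE}$ [17], proved that the local statistics of finite actions of free groups cannot be approximated algorithmically. Given proposed statistics, we construct a three-party communication problem with an explicit lower bound on its rate. A finite action with those statistics yields a protocol meeting the bound.

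The main work is the converse. From any protocol that nearly meets the bound, we recover a finite action on the $n$ sample positions. A fourth terminal then turns the communication problem into a key agreement problem.

## 2. Computation problems

A *$k$-party problem* consists of a finite random vector $Y=(Y_1,\dots,Y_k)$ and demands $W_i=W_i(Y)\in\{0,1\}^{\ell_i}$. Party $i$ observes $Y_i^n$ and wants $W_i^n$.

Let $\beta^+$ be the infimum of the total rates of deterministic broadcast protocols that meet all demands with block error probability tending to zero. The speaking order and message lengths may depend on $n$ but not on the inputs. When all demands are equal, $\beta^+$ is the amortized communication complexity in Theorem 2(a).

Define also
$$\beta^-=\liminf_{n\to\infty}\frac1n\inf\bigl\{I(L;Y^n):H(W_i^n\mid Y_i^n,L)=0\text{ for all }i\bigr\},$$
where $L$ is any finite random variable jointly distributed with $Y^n$.

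**Lemma 4.** For any finite random variables $L_n$,
$$\beta^-\le\liminf_{n\to\infty}\frac1n\Bigl(I(L_n;Y^n)+2\sum_iH(W_i^n\mid Y_i^n,L_n)\Bigr).$$
In particular, $\beta^-\le\beta^+$.

*Proof.* Order the values of $W_i^n$ by decreasing conditional probability given $(Y_i^n,L_n)$, and let $G_i$ be the rank of the actual value. The rank is at most the reciprocal of that probability, so $\mathbb E\log G_i\le H(W_i^n\mid Y_i^n,L_n)$. Comparison with the distribution $6/(\pi^2g^2)$ gives $H(G_i)\le2\mathbb E\log G_i+1$. Now take $L=(L_n,G_1,\dots,G_k)$. The last assertion follows from Fano's inequality. ∎

Sections 4–6 prove the following.

**Theorem 5.** Fix $\sigma>0$. There is no algorithm which, given a three-party problem and a positive integer $r$, always halts, accepts if $\beta^+<r$, and rejects if $\beta^->r+\sigma$.

## 3. From computation to secret keys

Tyagi, Narayan and Gupta [21] related secret keys to secure function computation. We need a relation that also preserves the communication rate.

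Take a $k$-party problem with $k\ge2$, and put $\ell=\sum_i\ell_i$. Let $\xi_i$ be uniform on $\{0,1\}^{\ell_i}$. Let $Z$ be a uniform string of length $\ell+1+\sum_i\lceil\log|\mathcal Y_i|\rceil$, where $\mathcal Y_i$ is the alphabet of $Y_i$. This length exceeds $\ell+\beta^+$. Take $Y,\xi_1,\dots,\xi_k,Z$ independent, and define a source on $k+1$ terminals by
$$X_0=T:=(W_i\oplus\xi_i)_{i=1}^k,\qquad X_i=(Y_i,\xi_i,Z)\quad(1\le i\le k).\tag{1}$$

**Proposition 6.** For this source, $C_S=\ell$, and $C_S(R)=\ell$ whenever $R>\ell+\beta^+$. For every $R\ge0$,
$$R\ge\ell+\beta^--3k\bigl(\ell-C_S(R)\bigr).\tag{2}$$
Consequently $\ell+\beta^-\le R_{\rm SK}\le\ell+\beta^+$.

*Proof.* For achievability, terminals $1,\dots,k$ run a protocol for their demands and then announce their estimates of $W_i^n\oplus\xi_i^n$. They encrypt every message with fresh bits of $Z^n$. With probability tending to one, all terminals obtain $K=T^n$. This key is uniform and independent of the transcript.

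For the converse, allow independent private randomness $\omega_i$, and assume only $I(K;F)=o(n)$. We omit the superscript $n$. We use the inequality
$$H(J\mid C)\le I(P;Q\mid C)+H(J\mid P,C)+H(J\mid Q,C),\tag{3}$$
which follows from $I(J;P\mid C)\le I(Q;P\mid C)+H(J\mid Q,C)$.

Suppose the key rate is $\ell-\eta$. Put $V_0=(X_0,\omega_0)$ and $V=(X_i,\omega_i)_{i\ge1}$, and let
$$w=\sum_{t:\ F_t\text{ is sent by terminal }0}I(F_t;V\mid F^{t-1}).$$
Initially $I(V_0;V)=n\ell$. Conditioning on a message of terminal 0 decreases this mutual information by the corresponding summand of $w$. Conditioning on any other message cannot increase it. Both sides recover $(K,T)$, so (3) and Fano's inequality give
$$n\ell-w\ge I(V_0;V\mid F)\ge H(K,T\mid F)-o(n)\ge n(\ell-\eta)+H(T\mid K,F)-o(n).$$
Hence $\eta\ge0$. Since each terminal recovers $K$, we also get
$$w+H(T\mid X_i,\omega_i,F)\le n\eta+o(n)\qquad(1\le i\le k).\tag{4}$$

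Fix $i\ge1$. Put $P=(\xi_i,\omega_i)$ and $Q=(Y,(\xi_{i'},\omega_{i'})_{i'\ne0,i})$. Then $I(P;Q\mid Y_i,Z)=0$.

Given $Y_i$, $Z$ and the earlier messages, a message of a terminal other than 0 is a function of $P$ alone or of $Q$ alone. Conditioning on it cannot increase this conditional mutual information. Conditioning on a message of terminal 0 increases it by at most $I(F_t;V\mid F^{t-1})$. With $L=(Z,F)$, it follows that
$$I(P;Q\mid Y_i,L)\le w.$$

Apply (3) twice with $C=(Y_i,L)$. The demand $W_i$ is a function of $Q$, and also of $(P,T)$. The string $\xi_i$ is a function of $P$, and also of $(Q,T)$. Use (4) for terminal $i$ in the first case, and for a terminal $i'\ne0,i$ in the second. This gives
$$H(W_i\mid Y_i,L)\le n\eta+o(n),\qquad H(\xi_i\mid Y_i,L)\le n\eta+o(n).\tag{5}$$
Since $Z$, $Y$ and $\xi=(\xi_i)_i$ are independent,
$$H(F)\ge I(F;Y,\xi\mid Z)=I(L;Y,\xi)\ge I(L;Y)+n\ell-kn\eta-o(n).\tag{6}$$
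Lemma 4 now gives $\beta^-\le R-\ell+3k\eta$, which proves (2). ∎

**Proof of Theorem 1(a) and (b).** Given a three-party problem, add $m-4$ copies of one party. This preserves $\beta^-$ and does not increase $\beta^+$. Form the source (1), with $k=m-1$.

If $\beta^+<r$, then $R_{\rm SK}<\ell+r$ and $C_S(\ell+r)=\ell$. If $\beta^->r+9k$, then $R_{\rm SK}>\ell+r+9k$ and $C_S(\ell+r)<\ell-3$. Either approximation algorithm would therefore contradict Theorem 5. ∎

Part (c) is proved in Section 6.

**Proof of Theorem 2.** In each case Theorem 5 applies with a sufficiently large $\sigma$.

(a) Give party $i$ the input $(Y_i,\xi_i)$, and let all parties demand $T$. The amortized complexity is at most $\ell+\beta^+$. Encrypting a protocol for $T$ shows that it is at least $R_{\rm SK}\ge\ell+\beta^-$.

(b) In computation broadcast, a server knowing $Y^n$ sends one message, and receiver $i$ decodes $W_i^n$ using $Y_i^n$. The server can simulate any protocol, so the optimal rate is at most $\beta^+$. By Lemma 4 and Fano's inequality it is at least $\beta^-$.

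(c) Pad the demands to a common length $\ell'$. In each channel use, the sender inputs $\xi\in\{0,1\}^{\ell'}$ and the relay inputs $r$ bits. The channel draws a fresh $Y$ and gives it to the relay. Receiver $i$ gets $Y_i$, $\xi\oplus W_i$ and the relay's input.

If $\beta^+<r$, the capacity is $\ell'$, because the relay can send protocol transcripts one block late. In general, let $L$ be the relay's input sequence. The pair $(Y^n,L)$ is independent of the message, so any achievable rate $C$ satisfies
$$nC\le n\ell'-H(W_i^n\mid Y_i^n,L)+o(n)\qquad(i=1,2,3).$$
Lemma 4 gives $C\le\ell'-(\beta^--r)/6$. ∎

**Proof of Theorem 3.** Blasiak, Kleinberg and Lubetzky [20] constructed an index coding instance whose asymptotic broadcast rate $\beta$ is strictly below its optimal $\mathbb F_2$-vector-linear rate $\lambda$. Let party 1 hold all the messages, which are uniform bits, and demand nothing. Let the other parties be the receivers. Then the source (1) is binary linear, and $R_{\rm SK}\le\ell+\beta$.

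Suppose a linear discussion achieves capacity. Then $L=(Z^n,F)$ is linear, and (5) and (6) hold with $\eta=0$. Let $L'$ be a basis of the linear forms in $Y^n$ that lie in the span of $L$. Then $H(L')=I(L;Y^n)$, and $L$ is independent of $Y^n$ given $L'$.

By (5), $H(W_i^n\mid Y_i^n,L')=o(n)$. Adding $o(n)$ linear forms to $L'$ therefore gives a zero-error linear index code. So $I(L;Y^n)\ge n\lambda-o(n)$, and by (6) the discussion rate is at least $\ell+\lambda$. ∎

## 4. A rigidity lemma for finite actions

### 4.1 Local statistics

Let $\Gamma$ be the free group on a finite set $S$. Let $B\subset\Gamma$ be a ball about the identity of radius at least 1, and put $q=|B|$. For a function $D:2^B\to[0,1]\cap\mathbb Q$, define
$$\operatorname{val}(D)=\sup_V\frac1{|V|}\sum_{v\in V}D(\{g\in B:vg=v\}),$$
where $V$ ranges over nonempty finite sets with a right $\Gamma$-action. This is the *sofic value* of a subgroup test [15], with its challenges averaged into one function $D$.

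**Theorem A** ([15, 16]). No algorithm, given $S$, $B$, $D$ and a rational $\theta>0$, computes $\operatorname{val}(D)$ to within $\theta$.

A *type* is a map $\tau:B\to[q^2]$. Its values are called colours. A *coloured action* is a finite action $V$ with a map $\chi:V\to[q^2]$ such that
$$\chi(vg)=\chi(vh)\iff vg=vh\qquad(v\in V,\ g,h\in B).\tag{7}$$
Condition (7) asks for a proper colouring of a graph of maximum degree less than $q^2$. So every finite action has such a colouring, and every proper partial colouring extends to one.

The type of $v$ is the map $g\mapsto\chi(vg)$. Let $\Sigma$ be the set of distributions of the type of a uniform point in a coloured action. Distances between distributions are in $\ell_1$. We have
$$\operatorname{val}(D)=\sup_{p\in\Sigma}D(p),\qquad D(p):=\sum_\tau p(\tau)\,D(\{g:\tau(g)=\tau(1)\}),\tag{8}$$
and $D(p)$ is 1-Lipschitz in $p$.

From now on, all constants in $O(\cdot)$ are computable from $S$ and $B$.

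### 4.2 Checks

A *check* is a tuple $j=(g,h,c,d)$ with $g,h,gh\in B$ and $c,d\in[q^2]$. It is a *point check* if $c=d$, and a *pair check* otherwise. For a sequence of types $\tau_1,\dots,\tau_n$, put
$$U_j=\{t:(\tau_t(g),\tau_t(gh))=(c,d)\},\qquad A_j=\{t:(\tau_t(1),\tau_t(h))=(c,d)\}.$$

Call a type distribution *balanced* if these two conditions have equal probability for every $j$. The balanced distributions form a rational polytope $\mathcal P$. In a coloured action, $v\mapsto vg$ is a bijection from $U_j$ to $A_j$. Hence $\Sigma\subseteq\mathcal P$.

A *slot* is a pair $(t,c)$ with $c\in\tau_t(B)$. A *sign array* $y$ assigns a value $y_{t,c}\in\{\pm1\}$ to every slot. It *extends* $x\in\{\pm1\}^n$ if $y_{t,\tau_t(1)}=x_t$ for all $t$. For $t\in U_j\cup A_j$, define
$$\phi_{t,j}(y)=\begin{cases}y_{t,c}&\text{if }c=d,\\ y_{t,c}\,y_{t,d}&\text{if }c\ne d.\end{cases}$$

We use the Friedgut–Kalai–Naor theorem.

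**Theorem B** ([18]). There is an absolute integer $\kappa\ge1$ with the following property. Every $\psi:\{\pm1\}^n\to\{\pm1\}$ differs from some function $\pm x_v$ on at most a $\kappa\bigl(1-\sum_{v}\hat\psi(\{v\})^2\bigr)$ fraction of inputs.

Number the checks $1,\dots,J$. Set $b=J+1$, $C_0=2Jb^J$ and $\Lambda=32\kappa C_0b$. Give check $j$ the weight
$$\mu_j=\begin{cases}\Lambda(b^{J+1}+b^j)&\text{for a point check},\\ b^j&\text{for a pair check}.\end{cases}$$
The weights let us separate the checks by the following *digit property*: if $\sum_jd_jb^j=0$ with integers $|d_j|\le J$, then every $d_j$ is zero.

Finally, define
$$\Phi(y,y')=\sum_j\mu_j\Bigl(\sum_{t\in U_j}\phi_{t,j}(y)\phi_{t,j}(y')-\sum_{t\in A_j}\phi_{t,j}(y)\phi_{t,j}(y')\Bigr).$$

**Lemma 7 (rigidity).** Let $0<\varepsilon\le1$, and suppose that
$$\sum_j\mu_j\bigl||U_j|-|A_j|\bigr|\le\varepsilon n.\tag{9}$$
Let $\mathcal G\subseteq\{\pm1\}^n$ have at least $2^{(1-\varepsilon)n}$ elements. Suppose each $x\in\mathcal G$ has an extension $y(x)$ such that
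$$\Phi(y(x),y(x'))\le\varepsilon n\qquad\text{for all }x,x'\in\mathcal G.$$
Then the empirical distribution of $\tau_1,\dots,\tau_n$ is within $O(\sqrt\varepsilon)$ of $\Sigma$.

*Proof.* Call the summands of $\Phi$ point terms or pair terms, according to their checks. We use three facts about them.

- A slot occurs in at most $2J$ terms. The pair terms containing it have total weight at most $C_0$.
- Every slot $(t,c)$ occurs in a point term on the $U$ side, namely for the check $(g,1,c,c)$ with $\tau_t(g)=c$.
- In a point term on the $A$ side, $\phi_{t,j}(y)=x_t$.

**Step 1: extend to the whole cube.** Let $\hat x$ be a point of $\mathcal G$ nearest to $x$, and let $\bar d$ be their mean Hamming distance for uniform $x$. The bounded differences inequality gives $2^{-\varepsilon n}\le e^{-2\bar d^2/n}$, so $\bar d\le\sqrt\varepsilon\,n$.

For $x\notin\mathcal G$, define $y(x)$ by taking $y(\hat x)$ and resetting each entry $y_{t,\tau_t(1)}$ to $x_t$.

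For $\rho\in[-1,1]^n$, let $\mathbb E_\rho$ denote expectation over $(x,x')$ with independent coordinate pairs, uniform marginals, and $\mathbb E_\rho x_vx'_v=\rho_v$. Changing one entry changes $\Phi$ by $O(1)$. Hence
$$\mathbb E_\rho\Phi(y(x),y(x'))\le O(\sqrt\varepsilon\,n)\qquad\text{for every }\rho.\tag{10}$$

**Step 2: approximate each entry by a coordinate.** For each slot, let $y^*_{t,c}(x)=\pm x_{f(t,c)}$ be a signed coordinate closest to the function $y_{t,c}(x)$. Let $\delta_{t,c}$ be the probability that the two differ. Note that $f(t,\tau_t(1))=t$ and $\delta_{t,\tau_t(1)}=0$. Put
$$\Delta=\sum_{j=(g,h,c,c)}\mu_j\sum_{t\in U_j}\delta_{t,c}.$$
Then $\sum_{(t,c)}\delta_{t,c}\le\Delta/\Lambda$.

Replacing $y$ by $y^*$ changes the expectation of a term by at most four times its weight times the sum of $\delta$ over its slots. So for every $\rho$, the total changes are at most
$$4\Delta\ \text{ for point terms},\qquad \frac{4C_0\Delta}{\Lambda}\le\frac{\Delta}{6\kappa}\ \text{ for pair terms}.\tag{11}$$

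For a position $v\in[n]$ and a point check $j=(g,h,c,c)$, put
$$\nu_j(v)=|\{t\in U_j:f(t,c)=v\}|,\qquad\nu'_j(v)=\mathbf 1[v\in A_j].$$
Summing over point checks, define
$$\deg v=\sum_j\nu_j(v),\qquad\alpha_v=\sum_j\mu_j\bigl(\nu_j(v)-\nu'_j(v)\bigr).$$
At most $\deg v$ slots are mapped to $v$ by $f$.

Call $v$ *good* if $\nu_j(v)=\nu'_j(v)$ for all point checks, and *bad* otherwise. If $v$ is good, then $\alpha_v=0$ and $\deg v\le J$. The checks $(g,1,c,c)$ also give
$$f(t,c)=v\text{ with }v\text{ good}\quad\Longrightarrow\quad\tau_v(1)=c.\tag{12}$$

Suppose $v$ is bad. If $\deg v\le J$, the digit property gives $|\alpha_v|\ge\Lambda$. If $\deg v>J$, then
$$\alpha_v/\Lambda\ge b^{J+1}(\deg v-J)-Jb^J\ge\deg v-J.$$
In both cases $|\alpha_v|\ge\Lambda\deg v/b$. With $\Theta=\sum_{v\text{ bad}}\deg v$, we obtain
$$\sum_v|\alpha_v|\ge32\kappa C_0\Theta.\tag{13}$$

The *endpoints* of a pair term are $f(t,c)$ and $f(t,d)$. Pair terms with a bad endpoint have total weight at most $C_0\Theta$. By (12), every other pair term has two distinct endpoints.

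**Step 3: bound $\Delta$.** We combine Theorem B with negative correlation, as in Kalai's work on Arrow's theorem [19]. Take $\rho_v=-1/2$ for all $v$. For $\psi=y_{t,c}$, Fourier expansion gives
$$\mathbb E_\rho\psi(x)\psi(x')=\sum_{I\subseteq[n]}\bigl(-\tfrac12\bigr)^{|I|}\hat\psi(I)^2\ge-\frac12+\frac38\Bigl(1-\sum_v\hat\psi(\{v\})^2\Bigr)\ge-\frac12+\frac{\delta_{t,c}}{3\kappa}.$$
On the $A$ side the corresponding expectation is exactly $-1/2$. By (9), the point terms contribute at least $\Delta/(3\kappa)-\varepsilon n$ to the left side of (10).

Under $y^*$, the product in a pair term has expectation $1/4$ if the endpoints differ, and $1$ otherwise. By (9) and (11), the pair terms contribute at least $-C_0\Theta-\Delta/(6\kappa)-\varepsilon n$. Therefore
$$\Delta\le6\kappa C_0\Theta+O(\sqrt\varepsilon\,n).\tag{14}$$

**Step 4: few counts disagree.** Let $e$ be an unordered pair of distinct good positions, and let $j$ be a pair check. Let $\nu_j(e)$ count the $t\in U_j$ whose term has endpoint set $e$, and let $\nu'_j(e)$ count such $t\in A_j$. Both counts are at most $J$, since good positions have degree at most $J$. Summing over pair checks, put
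$$\alpha_e=\sum_jb^j\bigl(\nu_j(e)-\nu'_j(e)\bigr).$$
Call $e$ a *bad pair* if the two counts differ for some $j$. By the digit property, $|\alpha_e|\ge1$ for every bad pair.

Now evaluate $\mathbb E_\rho\Phi(y^*(x),y^*(x'))$ and use (10), (11) and (14). For every $\rho$,
$$\sum_v\alpha_v\rho_v+\sum_{e=\{v,w\}}\alpha_e\rho_v\rho_w\le C_0\Theta+5\Delta+O(\sqrt\varepsilon\,n)\le31\kappa C_0\Theta+O(\sqrt\varepsilon\,n).\tag{15}$$
Take $\rho_v=\operatorname{sgn}\alpha_v$. This vanishes at good positions, so the second sum is zero. Comparing with (13) gives $\Theta=O(\sqrt\varepsilon\,n)$.

The graph of bad pairs has maximum degree at most $2J^2$. It therefore has a matching containing at least a $1/(4J^2)$ fraction of its edges. Independently for each matched edge $e=\{v,w\}$, choose a uniform sign $\rho_v$ and put $\rho_w=\rho_v\operatorname{sgn}\alpha_e$. Put $\rho=0$ elsewhere.

The mean of the left side of (15) is then the sum of $|\alpha_e|$ over the matching. So there are $O(\sqrt\varepsilon\,n)$ bad pairs.

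**Step 5: construct the action.** For $g\in B$, put $t*g=f(t,\tau_t(g))$. Call $t$ *regular* if, for every $g\in B$, the position $t*g$ is good and lies in no bad pair. The number of irregular positions is at most $\Theta$ plus $2J$ times the number of bad pairs. This is $O(\sqrt\varepsilon\,n)$.

We claim that for regular $t$,
$$(t*g)*h=t*(gh)\qquad\text{whenever }g,h,gh\in B.\tag{16}$$
Put $v=t*g$, $w=t*(gh)$, $c=\tau_t(g)$, $d=\tau_t(gh)$ and $j=(g,h,c,d)$. Then $t\in U_j$.

- If $c=d$, then $v=w$. Since $v$ is good, $v\in A_j$. Hence $\tau_v(h)=\tau_v(1)$, and so $v*h=v$.
- If $c\ne d$, the pair $\{v,w\}$ is not bad. So some $t'\in A_j$ has $\{t',t'*h\}=\{v,w\}$. We have $\tau_{t'}(1)=c$, whereas $\tau_w(1)=d$ by (12). Hence $t'=v$ and $v*h=w$.

This proves (16).

By (12) and the checks $(s,1,c,c)$, each good position has exactly one preimage under $t\mapsto t*s$. For each $s\in S$, we can therefore choose a permutation of $[n]$ that sends $t$ to $t*s$ whenever $t*s$ is good. These permutations define a right action of $\Gamma$. Since $B$ is connected in the Cayley graph, (16) shows that $tg=t*g$ for all regular $t$ and all $g\in B$.

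Set $\chi(v)=\tau_v(1)$. For regular $t$, (12) gives $\chi(tg)=\tau_t(g)$. Condition (7) also holds at $t$, because equal colours name the same slot.

Erase the colours of all points $tg$ with $t$ irregular and $g\in B$. Extend the remaining proper partial colouring to one satisfying (7). In the resulting coloured action, all but $O(\sqrt\varepsilon\,n)$ positions $t$ have type $\tau_t$. ∎

## 5. The three-party problem

Fix a rational $p\in\mathcal P$ and a positive integer $M$. We define a problem $\mathcal Q(p,M)$ by describing its $t$-th sample.

Draw $\tau_t\sim p$. Given $\tau_t$, draw the following independently and uniformly:

- a sign $y_{t,c}$ for each $c\in\tau_t(B)$, with $x_t:=y_{t,\tau_t(1)}$;
- two strings $u_{t,j,+},u_{t,j,-}\in\{0,1\}^{M\mu_j}$ for each $j$ with $t\in U_j$;
- two strings $a_{t,j,+},a_{t,j,-}\in\{0,1\}^{M\mu_j}$ for each $j$ with $t\in A_j$.

Membership in $U_j$ and $A_j$ depends only on $\tau_t$, so the samples are i.i.d. We say that $y$ *selects* the strings $u_{t,j,\phi_{t,j}(y)}$ and $a_{t,j,\phi_{t,j}(y)}$.

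| Party | Observes | Wants |
|---|---|---|
| 1 | $\tau,\ x,\ a,\ u$ | $y$ |
| 2 | $\tau,\ a$ | $u$ |
| 3 | $\tau,\ y$, and the selected $u$-strings | the selected $a$-strings |

Demands are padded to fixed lengths. Let $|u_t|$ be the total length of the $u$-strings in sample $t$, and put
$$\beta_0=\mathbb E\bigl[\,|\tau_t(B)|-1+|u_t|\,\bigr].$$
This rational number is the conditional entropy of one sample given its $\tau$, $x$ and $a$.

**Lemma 8 (achievability).** $\beta^+\le\beta_0+O\bigl(M\operatorname{dist}(p,\Sigma)\bigr)$.

*Proof.* Let $\gamma>\operatorname{dist}(p,\Sigma)$. Fix a coloured action $V$ whose type distribution is at distance less than $\gamma$ from $p$, and take $\lfloor n/|V|\rfloor$ disjoint copies of it.

With probability tending to one, their points can be matched to sample positions of the same type, leaving at most $\gamma n$ unmatched on each side. All parties know $\tau^n$, so they can choose the same matching. Identify matched points with their positions.

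Party 3 sends one bit for each slot $(t,c)$ with $c\ne\tau_t(1)$. Write $c=\tau_t(g)$. If $t$ and $tg$ are matched, the bit is $y_{t,c}x_{tg}$, which is well defined by (7). Otherwise the bit is $y_{t,c}$. Party 1 now knows $y$.

Consider a check $j=(g,h,c,d)$ and a position $t\in U_j$ such that $t$, $tg$ and $tgh$ are matched. Then $tg\in A_j$. Both $\phi_{t,j}(y)$ and $\phi_{tg,j}(y)$ equal $\prod_{v\in\{tg,tgh\}}x_v$, up to signs known to all parties. So $\phi_{t,j}(y)=s\,\phi_{tg,j}(y)$ for a known sign $s$. Party 1 sends
$$u_{t,j,sz}\oplus a_{tg,j,z}\qquad(z=\pm1).$$
It also sends, uncoded, every $u$-string and $a$-string that occurs in none of these sums. Parties 2 and 3 can now decode their demands.

Each $u$-string is used exactly once. For each $j$, at most $3\gamma n$ positions have uncoded $a$-strings. Pad the two messages to fixed lengths, and declare an error on atypical type sequences. The rate is at most $\beta_0+6\gamma M\sum_j\mu_j+o(1)$. ∎

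**Lemma 9 (converse).** Let $0<\varepsilon\le1/5$ and $M\ge(2q+1)/\varepsilon$. If $\beta^-<\beta_0+\varepsilon$, then $\operatorname{dist}(p,\Sigma)=O(\sqrt\varepsilon)$. The constant does not depend on $M$.

*Proof.* For arbitrarily large $n$, there is an $L$ that permits exact decoding and satisfies $I(L;Y^n)\le n(\beta_0+\varepsilon)$. Write $a,u,x,y$ for the full arrays of $n$ samples. Let $N=N(\tau^n)$ be the total length of $a$. Since $H(Y^n\mid\tau^n)=n\beta_0+n+\mathbb EN$,
$$H(Y^n\mid\tau^n,L)\ge n+\mathbb EN-\varepsilon n.$$

Condition on $(\tau^n,L)$. Party 2's decoder makes $u$ a function of $a$ alone. Party 1's decoder then makes $y$ a function $y(a,x)$. So $(a,x)$ determines $Y^n$.

Let $\Omega$ be the conditional support of $(a,x)$. The quantity $n+N-\log|\Omega|$ is nonnegative and has mean at most $\varepsilon n$. So with probability at least $1/2$,
$$|\Omega|\ge2^{N+(1-2\varepsilon)n}.\tag{17}$$
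Since $p$ is balanced, for large $n$ we can fix a value of $(\tau^n,L)$ for which (17) and (9) hold and the empirical type distribution is within $\varepsilon$ of $p$.

Consider two sign arrays $y,y'$. Let $MN_U$ be the total length of the $u$-strings selected by at least one of them. Define $MN_A$ in the same way for the $a$-strings. Two signs $\phi,\phi'$ take $(3-\phi\phi')/2$ distinct values, so by (9),
$$N_A-N_U=\tfrac12\Phi(y,y')+\tfrac32\sum_j\mu_j\bigl(|A_j|-|U_j|\bigr)\ge\tfrac12\Phi(y,y')-\tfrac32\varepsilon n.$$

Call $a$ *compressible* if there are $(a,x),(a,x')\in\Omega$ such that $y=y(a,x)$ and $y'=y(a,x')$ satisfy $\Phi(y,y')>5\varepsilon n$. In that case $N_A-N_U>\varepsilon n$.

The two realizations have the same $u$, because $u$ depends only on $a$. By running party 3's decoder twice, we can therefore recover $a$ from:

- the arrays $y$ and $y'$, which take at most $2qn$ bits;
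- the $MN_U$ selected bits of $u$;
- the $N-MN_A$ unselected bits of $a$.

Hence at most $2^{2qn+N-M\varepsilon n}\le2^{N-n}$ values of $a$ are compressible. They account for at most $2^N$ points of $\Omega$, which is at most half of $\Omega$ for large $n$.

So for some incompressible $a$, the set $\mathcal G=\{x:(a,x)\in\Omega\}$ has at least $2^{(1-2\varepsilon)n-1}\ge2^{(1-5\varepsilon)n}$ elements. Apply Lemma 7 to the extensions $y(a,x)$, with $5\varepsilon$ in place of $\varepsilon$. ∎

## 6. Uncomputability

**Proof of Theorem 5.** Suppose such an algorithm exists. Grouping $s$ samples into one gives a problem whose $\beta^+$ is at most $s\beta^+$ and whose $\beta^-$ is at least $s\beta^-$. By choosing $s$ suitably, we can therefore use the algorithm with any positive rational threshold and gap.

Let $S,B,D,\theta$ be as in Theorem A. Compute an integer $C$ bounding the constants in Lemmas 8 and 9. Then choose, in this order:

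1. a rational $\varepsilon\in(0,1/5]$ with $C\sqrt\varepsilon\le\theta$;
2. the integer $M=\lceil(2q+1)/\varepsilon\rceil$;
3. a rational $\gamma\in(0,\theta]$ with $CM\gamma<\varepsilon/3$;
4. a finite $\gamma$-net of the polytope $\mathcal P$, consisting of rational points of $\mathcal P$.

For each $p$ in the net, run the algorithm on $\mathcal Q(p,M)$ with threshold $\beta_0+\varepsilon/3$ and gap $\varepsilon/3$.

By Lemma 8, every net point within $\gamma$ of $\Sigma$ is accepted. So every point of $\Sigma$ is within $\theta$ of an accepted point. Conversely, an accepted point has $\beta^-\le\beta_0+2\varepsilon/3$, so by Lemma 9 it is within $\theta$ of $\Sigma$.

By (8), the maximum of $D(p)$ over accepted points is within $\theta$ of $\operatorname{val}(D)$. This contradicts Theorem A. ∎

**Proof of Theorem 1(c).** Use the same parameters and the same net. For each $p$ in the net, form the $m$-terminal source (1) from $\mathcal Q(p,M)$, duplicating a party if $m>4$. Run two searches in parallel, and stop when either succeeds:

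- Accept $p$ on finding a coloured action whose type distribution is within $2\theta$ of $p$.
- Reject $p$ on finding a listed lower bound greater than $\ell+\beta_0+\varepsilon/2$.

If the first search never succeeds, then $\operatorname{dist}(p,\Sigma)>\theta$. Lemma 9 and Proposition 6 then give $R_{\rm SK}\ge\ell+\beta_0+\varepsilon$, so the second search succeeds.

By Lemma 8 and Proposition 6, no point within $\gamma$ of $\Sigma$ is rejected. The maximum of $D(p)$ over accepted points is therefore within $2\theta$ of $\operatorname{val}(D)$. This again contradicts Theorem A. ∎

## 7. What remains open

Theorem 1 leaves open the computability of $R_{\rm SK}$ for three terminals. Its sources are nonlinear, so it also leaves open whether $R_{\rm SK}$ can be approximated for finite linear sources. It does not settle the other question raised in [2], that of characterizing the sources for which communication for omniscience is optimal.
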